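\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\s}{\mathfrak{s}}
\renewcommand{\t}{\mathfrak{t}}
\newcommand{\SW}{\mathit{SW}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HFa}{\widehat{\mathit{HF}}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\CFA}{\widehat{\mathit{CFA}}}
\newcommand{\CFD}{\widehat{\mathit{CFD}}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tV}{\widetilde V}
\newcommand{\tZ}{\widetilde Z}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Ozsv\'ath--Szab\'o and Seiberg--Witten invariants]{The Ozsv\'ath--Szab\'o and Seiberg--Witten invariants agree over the integers}
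\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integer-valued Ozsv\'ath--Szab\'o invariant of a closed oriented smooth 4-manifold with $b^+>1$ equals its Seiberg--Witten invariant, up to the sign that its definition leaves undetermined. This was conjectured by Ozsv\'ath and Szab\'o. The proof shows that both invariants can be read off from the action of $H_1$ on the Floer homology of the boundary of a Stein domain. The grading by homotopy classes of plane fields singles out the element on which to act.
\end{abstract}

\maketitle

\section{Introduction}

For a closed connected oriented smooth 4-manifold $X$ with $b^+(X)>1$ and a Spin$^c$ structure $\s$, Ozsv\'ath and Szab\'o~\cite{os4} used holomorphic triangles to define a homomorphism
$$\Phi_{X,\s}:\A(X)\to\Z,\qquad \A(X)=\Z[U]\otimes\Lambda^*(H_1(X)/\Tors),$$
up to an overall sign. They conjectured~\cite[\S1]{os4} that it is the Seiberg--Witten invariant $\SW_{X,\s}$. The two invariants are known to share many formal properties and to agree in many examples, see~\cite{os4,ossymp,jmprod,rob}.

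The analogous statement in dimension three is a theorem. Heegaard Floer homology is isomorphic to monopole Floer homology, by work of Kutluhan, Lee and Taubes~\cite{klt}, and by work of Colin, Ghiggini and Honda~\cite{cgh} combined with that of Taubes~\cite{tech}. Huang and Ramos gave Heegaard Floer homology an absolute grading by homotopy classes of plane fields~\cite{hr1} and extended it to bordered Floer homology~\cite{hr2}. The second of the two isomorphisms preserves this grading~\cite{ram,cg}. These papers do not show that either isomorphism commutes with general cobordism maps (see~\cite{iida} for a recent discussion), so they do not directly compare the invariants of 4-manifolds. In this paper we show that the three-dimensional results nevertheless imply the conjecture.

We first recall how the invariants arise from Floer homology. Write $H^-$ and $H^+$ either for $\HF^-$ and $\HF^+$, or for the ``from'' and ``to'' versions of monopole Floer homology~\cite{km}. Write $I_{X,\s}$ for $\Phi_{X,\s}$ or $\SW_{X,\s}$ accordingly. Give $U$ degree $2$ and $H_1$ degree $1$. Then $I_{X,\s}$ is supported in degree
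$$d(\s)=\tfrac14\big(c_1(\s)^2-2\chi(X)-3\sigma(X)\big).$$
The groups $H^\pm(Y)$ of a 3-manifold are modules over $\A(Y)$, and a 4-manifold with boundary $Y$ has a relative invariant in $H^-(Y)$. One computes $I_{X,\s}$ by cutting $X$ into two suitable pieces and pairing their relative invariants. For a homogeneous element $x$ of a Floer group, let $\dv(x)$ be the largest integer that divides $x$ modulo torsion, with $\dv(x)=0$ if $x$ has finite order. Our results are the following.

\begin{thm}\label{thm:main}
Let $X$ be a closed connected oriented smooth 4-manifold with $b^+(X)>1$, and let $\s$ be a Spin$^c$ structure on $X$. Then
$$\Phi_{X,\s}=\pm\,\SW_{X,\s}$$
as homomorphisms $\A(X)\to\Z$.
\end{thm}

\begin{rmk}
There is no assumption on $\pi_1(X)$ or on $d(\s)$, and no sum over Spin$^c$ structures. Since the equality is one of integers, quantitative results on $\SW$ pass to $\Phi$. For example, on a symplectic manifold $\Phi$ computes the Gromov invariants up to sign~\cite{tgr}, and on a knot surgery manifold of Fintushel and Stern~\cite{fs} it is given, up to the sign of each coefficient, by their formula involving the Alexander polynomial. The simple type theorem announced in~\cite{simple} also passes to $\Phi$.
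\end{rmk}

Theorem~\ref{thm:main} follows from a formula for $I_{X,\s}$ in which no cobordism map appears.

\begin{thm}\label{thm:module}
Given $X$ and $\s$ as above, there exist a Stein fillable 3-manifold $\tZ$, a torsion Spin$^c$ structure $\t$ on $\tZ$, an additive map $\theta:\A(X)\to\A(\tZ)$ and an integer $m\ge1$, such that the following hold in both theories.
\begin{enumerate}[(a)]
\item The highest nonzero graded piece of $H^-(\tZ,\t)/\Tors$ is infinite cyclic.
\item If $e$ generates this piece and $z\in\A(X)$ has degree $d(\s)$, then
$$\dv(\theta(z)\cdot e)=m\,|I_{X,\s}(z)|.$$
\end{enumerate}
\end{thm}

The idea is to take one of the two pieces of $X$ and replace the core of each of its 2-handles by a surface of large genus. The result is a Stein domain, so its relative invariant is primitive. If the cut is well chosen, the added genus also raises the degree of this invariant above that of every other class. The invariant can then be recognized from the graded module alone. Acting on it by half of the new curves recovers the invariant of the original piece.

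Making a handlebody Stein by changing its attaching circles is an idea of Gompf~\cite{gompf} and of Akbulut and Matveyev~\cite{akm}. The Floer homology of a handle of higher genus was first computed, for disk bundles, by Ozsv\'ath and Szab\'o~\cite{osknot,osint} and by Jabuka and Mark~\cite{jm}.

\begin{rmk}\label{rmk:found}
We use the integral Heegaard Floer cobordism maps as they are constructed in~\cite{os4}, where they are defined up to sign. The properties we need are listed in \S\ref{sub:formal}. The naturality of the groups, on which that construction relies, was proved later: modulo two in~\cite{jtz}, and over $\Z$ up to sign in~\cite{gar}. Our own Floer homology computations are dimension bounds over $\Z/2$, and involve no signs.
\end{rmk}

In \S\ref{sec:floer} we collect what we need from the two theories. In \S\ref{sec:top} we construct Stein domains whose relative invariants lie in the top degree. In \S\ref{sec:dec} we cut a blow-up of $X$ into two such domains and a cobordism made of null-homologous 2-handles. Theorems~\ref{thm:module} and~\ref{thm:main} are proved in \S\ref{sec:comp}.

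\section{The two Floer theories}\label{sec:floer}

This section lists the published results on the two theories that we use, and draws two consequences. Manifolds are smooth and oriented. Coefficients are in $\Z$, except that the hat versions of Heegaard Floer homology are always taken over $\F=\Z/2$. The symbol $\Tors$ denotes the subgroup of elements of finite order. The ring $\A(M)$ is defined for any manifold $M$ as it was for $X$.

\subsection{The formal properties}\label{sub:formal}
In the following list, 3-manifolds are closed and connected, their Spin$^c$ structures are torsion, and cobordisms are connected. We often omit Spin$^c$ structures that are obtained by restriction. For Heegaard Floer theory the properties are proved in~\cite{os4} and~\cite[Thm.~1.1]{ossymp}, with the canonical orientation system of~\cite[\S10]{osprop}. For monopole Floer theory see~\cite[\S3, \S\S25--28, \S39]{km} and~\cite{tsymp}.

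\begin{enumerate}[(F1)]
\item The groups $H^\pm(Y,\t)$ are $\Q$-graded $\A(Y)$-modules, finitely generated in each degree. An element of $\A(Y)$ of degree $k$ lowers degrees by $k$. The group $H^-$ vanishes in high degrees, and $H^-(S^3)=\Z[U]$ with $1$ in degree $0$. There is a connecting homomorphism $\partial:H^+\to H^-$, which raises degrees by one.

\item A Spin$^c$ cobordism $(W,\s)$ from $Y_0$ to $Y_1$ and a homogeneous $z\in\A(W)$ determine, up to sign, a map $F_{W,\s}(z):H^-(Y_0)\to H^-(Y_1)$ of degree
$$\tfrac14\big(c_1(\s)^2-2\chi(W)-3\sigma(W)\big)-\deg z.$$
Multiplying $z$ by a class that comes from $\A(Y_i)$ has the same effect, up to sign, as acting by that class on $H^-(Y_i)$. If $W=W_1\cup W_2$, then
$$F_{W_2,\s_2}(z_2)\circ F_{W_1,\s_1}(z_1)=\sum_{\s|W_i=\s_i}\pm F_{W,\s}(z_1z_2).$$

\item There are pairings $H^+_{-j}(Y,\t)\otimes H^-_j(-Y,\t)\to\Z$, which are perfect modulo torsion. The kernel of $\partial$ in the first factor pairs trivially with the image of $\partial$ in the second. If $b^+(W)>0$, then $F_{W,\s}(z)$ takes values in the image of $\partial$.
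\end{enumerate}

These statements fix our normalization of the gradings, which differs by a shift from those of~\cite{os4} and~\cite{km}. If $N$ is a compact connected 4-manifold with connected boundary, we remove a ball, regard it as a cobordism from $S^3$, and write $F_{N,\s}(z)\in H^-(\partial N)$ for the image of $1$.\footnote{A Heegaard Floer cobordism map involves a path between basepoints. For relative invariants the choice does not matter, because the ball can be dragged along the path. For the other maps below any choice will do.} The element $F_{N,\s}(1)$ has degree
\begin{equation}\label{eq:delta}
\delta(N,\s)=\tfrac14\big(c_1(\s)^2-2\chi(N)-3\sigma(N)+2\big).
\end{equation}

\begin{enumerate}[(F1)]
\setcounter{enumi}{3}
\item Suppose that $X=V\cup_ZR$ is closed, that $b^+(V)$ and $b^+(R)$ are positive, and that $H_2(Z)\to H_2(X)$ is zero. Then
$$I_{X,\s}(z)=\pm\big\langle \partial^{-1}F_{V,\s}(z),\,F_{R,\s}(1)\big\rangle\qquad\text{for }z\in\A(V).$$
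Moreover, $I_{X,\s}$ is unchanged up to sign if we blow up $X$ and extend $\s$ so that $c_1$ is $\pm1$ on the exceptional sphere.

\item If $(X,\Omega)$ is closed and symplectic, with $b^+>1$ and canonical Spin$^c$ structure $\mathfrak k$, then $I_{X,\mathfrak k}(1)=\pm1$. If $\s\ne\mathfrak k$ and $c_1(\s)\cdot[\Omega]=c_1(\mathfrak k)\cdot[\Omega]$, then $I_{X,\s}=0$.
\end{enumerate}

The pairing in (F4) is well defined by (F3). The condition on $H_2(Z)$ says that the coboundary $H^1(Z)\to H^2(X)$ vanishes, and it forces $\s|Z$ to be torsion.

\subsection{Comparison of the groups}
We need two results relating the theories. In both, $\t$ is a torsion Spin$^c$ structure on a closed connected 3-manifold $Y$.

\begin{thm}[{\cite[Thm.~1.4]{klt}}]\label{thm:klt}
The groups $H^\pm(Y,\t)$ of the two theories are isomorphic as relatively graded $\A(Y)$-modules, by isomorphisms that commute with $\partial$.
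\end{thm}

\begin{thm}[\cite{cgh,tech,hr1,ram,cg}]\label{thm:graded}
For each $j\in\Q$, the dimension of $H^-_j(Y,\t;\F)$ is the same in the two theories.
\end{thm}

The papers cited in Theorem~\ref{thm:graded} give an isomorphism between the two versions of $H^+(-Y;\F)$ that preserves the gradings by homotopy classes of plane fields. In either theory the plane field determines the rational degree: if $N$ is almost complex with boundary $Y$, then the field of complex tangencies on $Y$ corresponds to the degree $-\delta(N,\s)$ in $H^+(-Y)$. The form stated above follows by duality.

\subsection{Circles and Stein domains}
The next two lemmas hold in both theories. Versions of them are known: see~\cite{dlvw} for the first and~\cite{kmcontact,pla} for the second. We derive the integral statements from (F1)--(F5).

\begin{lemma}\label{lem:circle}
Let $(N,\s)$ have connected boundary, with $\s|\partial N$ torsion. Let $N'$ be obtained by replacing a neighborhood $S^1\times B^3$ of a circle $\gamma$ in the interior of $N$ by $D^2\times S^2$. Then, for $z\in\A(N\setminus\gamma)$,
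$$F_{N,\s}(z\gamma)=\sum_{\s'}\pm F_{N',\s'}(z),$$
where $\s'$ runs over the Spin$^c$ structures that agree with $\s$ outside the neighborhood.
\end{lemma}

\begin{proof}
The module $H^-(S^1\times S^2)$ is free of rank one over $\A(S^1\times S^2)$. This is standard for $\HF^-$, and Theorem~\ref{thm:klt} gives it in the other theory. Call the generator $\Theta$. Each of $S^1\times B^3$ and $D^2\times S^2$ becomes $B^4$ when one handle is attached. So by (F2), each of their relative invariants is sent to $\pm1$ by a $\Z[U]$-linear map to $\Z[U]$. Their degrees are $1/2$ and $-1/2$, so they are $\pm\Theta$ and $\pm\gamma\Theta$.

Now apply to $\gamma\Theta$ the map induced by $N\setminus(S^1\times B^3)$, and use (F2) for both fillings. For the filling $S^1\times B^3$ the sum has one term, because $H^1(S^1\times B^3)\to H^1(S^1\times S^2)$ is onto.
\end{proof}

\begin{lemma}\label{lem:stein}
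Let $\s$ be induced by a Stein structure on $N$, with $\s|\partial N$ torsion. Then some homomorphism $H^-(\partial N,\s)\to\Z$ sends $F_{N,\s}(1)$ to $\pm1$.
\end{lemma}

\begin{proof}
Embed $N$ symplectically in a closed symplectic manifold $(X,\Omega)$ with $b^+(X\setminus N)\ge2$, see~\cite{eh,pla}. Let $R\subset X\setminus N$ be a tubular neighborhood of a connected surface of positive square, and write $X=N\cup W\cup R$. Then $b^+(W)>0$ and $H_2(\partial R)\to H_2(R)$ is zero. By (F3), the formula
$$x\mapsto\big\langle\partial^{-1}F_{W,\mathfrak k}(1)(x),\,F_{R,\mathfrak k}(1)\big\rangle$$
defines a homomorphism. By (F2) and (F4), its value on $F_{N,\s}(1)$ is a sum $\sum\pm I_{X,\s'}(1)$, in which $\mathfrak k$ occurs once and each $\s'$ differs from $\mathfrak k$ by the Poincar\'e dual of a surface in $\partial N$. Since $\Omega$ is exact on $\partial N$, (F5) shows that the sum is $\pm1$.
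\end{proof}

\section{The top degree}\label{sec:top}

We now look for 4-manifolds whose relative invariants are determined by their degrees.

\subsection{Extremal Stein domains}

\begin{definition}
Let $N$ be a compact connected 4-manifold with connected boundary. The pair $(N,\s)$ is \emph{extremal} if $\s$ is induced by a Stein structure, $\s|\partial N$ is torsion, and $\HFa(\partial N,\s)$ vanishes above degree $\delta(N,\s)$ and has dimension at most one in that degree.
\end{definition}

\begin{prop}\label{prop:top}
If $(N,\s)$ is extremal, then in both theories the highest nonzero graded piece of $H^-(\partial N,\s)/\Tors$ is infinite cyclic and is generated by $F_{N,\s}(1)$.
\end{prop}

\begin{proof}
Put $\delta=\delta(N,\s)$. Over $\F$, the quotient $\HF^-/U\HF^-$ injects into $\HFa$, preserving degrees. In particular the highest nonzero piece of $\HF^-(\partial N,\s;\F)$ injects into $\HFa$. So $H^-(\partial N,\s;\F)$ vanishes above degree $\delta$ and has dimension at most one in degree $\delta$. By Theorem~\ref{thm:graded} this holds in both theories. By universal coefficients, $H^-_j(\partial N,\s)$ has rank zero for $j>\delta$ and rank at most one for $j=\delta$. Lemma~\ref{lem:stein} completes the proof.
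\end{proof}

The manifolds $B^4$ and $S^1\times B^3$ are extremal. A boundary connected sum of extremal pairs is extremal: it is Stein, $\delta$ is additive, and $\HFa$ satisfies the K\"unneth formula.

\subsection{Handles of higher genus}
Let $\Sigma_g$ be the compact surface of genus $g$ with one boundary component. To attach a \emph{handle of genus $g$} along a framed knot $K\subset\partial N$ means to glue $\Sigma_g\times D^2$ to $N$ by identifying $\partial\Sigma_g\times D^2$ with a neighborhood of $K$. Equivalently, we attach $2g$ 1-handles and then a 2-handle along $K\#B_g$, where
$$B_g=\partial\Sigma_g\times\{0\}\subset\partial(\Sigma_g\times D^2)=\#^{2g}S^1\times S^2$$
is the Borromean knot. In a Kirby diagram the new 1-handles are $g$ pairs of dotted circles, and each pair forms the Borromean rings with a small loop of $K$.

The knot $B_g$ has a Legendrian representative with $tb=2g-1$ and $rot=0$, see~\cite{gompf} and~\cite[\S11.2]{gs}. Summing with it raises the contact framing of a Legendrian knot by $2g$. A stabilization lowers the contact framing by one and changes $rot$ by either of $\pm1$. Recall that a Stein structure extends over a 2-handle whose framing is one less than the contact framing, and that the relative Chern class on the handle is given by $rot$~\cite[Prop.~2.3]{gompf}.

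We also recall the integer surgery formula~\cite[\S4]{osint}, in its graded form for a null-homologous knot $K\subset Y$ and a torsion Spin$^c$ structure $\t$. Let $W$ be the trace of $n$-surgery. Let $\s_k$ be the extension of $\t$ whose Chern class takes the value $2k-n$ on a capped Seifert surface. If $n=0$ we only consider $k=0$. Let $w_k$ be the degree of $F_{W,\s_k}(1)$, so that $w_{k+n}=w_k+2k$. Then $\HFa(Y_n(K),\s_{k_0})$ is the homology of the mapping cone of
$$v+h:\bigoplus_{k\in k_0+n\Z}\widehat A_k\longrightarrow\bigoplus_{k\in k_0+n\Z}\widehat B_k .$$
Here $\widehat B_k$ is $\widehat{\mathit{CF}}(Y,\t)$ with degrees raised by $w_k$, and $\widehat A_k$ is the subquotient $C\{\max(i,j-k)=0\}$ of the knot Floer complex with degrees raised by $w_k+1$. The map $v:\widehat A_k\to\widehat B_k$ is a quasi-isomorphism for $k\ge g(K)$, and $h:\widehat A_k\to\widehat B_{k+n}$ is one for $k\le-g(K)$.

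A generator $x$ of the knot Floer complex, of Maslov grading $\gr(x)$ and Alexander grading $A(x)$, gives one generator of $\widehat A_k$. Before the shift, its degree is
$$\gr(x)-2\max(0,A(x)-k)\le\gr(x)-A(x)+k.$$
So if $\gr-A\le C$ on all generators, then $\widehat A_k$ is supported in degrees at most
\begin{equation}\label{eq:bound}
C+1+\tfrac12(w_k+w_{k+n}).
\end{equation}
The group $\HFK(B_g)$ has dimension $4^g$ and is supported on the line $\gr=A$, see~\cite[\S9]{osknot}. By the K\"unneth formula~\cite[\S7]{osknot}, a constant $C$ that works for $K$ also works for $K\#B_g$, for every $g$. On the other hand, the top degree of $\HFa(\#^{2g}S^1\times S^2)$ is $g$, and there it has dimension one. The next two propositions rest on this contrast.

\begin{prop}\label{prop:null}
Let $(N,\s)$ be extremal and let $K\subset\partial N$ be null-homologous. Let $N_g$ be obtained by attaching a handle of genus $g$ along $K$ with framing zero, and extend $\s$ so that $c_1$ vanishes on the capped Seifert surface. Then $(N_g,\s)$ is extremal for all large $g$.
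\end{prop}

\begin{proof}
Make $K$ Legendrian. Since $tb(K)+rot(K)$ is odd, for large $g$ we can stabilize $K\#B_g$ to have $tb=1$ and $rot=0$. This gives the required Stein structure.

Put $\delta=\delta(N,\s)$. By~\eqref{eq:delta}, $\delta(N_g,\s)=\delta+g-1/2$. Apply the surgery formula to $K\#B_g$ with $n=0$ and $w_0=-1/2$. The homology of $\widehat B_0$ vanishes above degree $\delta+g-1/2$, and has dimension at most one in that degree. By~\eqref{eq:bound}, $\widehat A_0$ is supported in degrees at most $C+1/2$, where $C$ does not depend on $g$. So it suffices to take $g>C-\delta+1$.
\end{proof}

Taking the unknot in $\partial B^4$, we see that $G\times D^2$ with $c_1=0$ is extremal for every closed connected surface $G$ of sufficiently large genus.

\begin{prop}\label{prop:bundle}
Let $N$ be the disk bundle of Euler number $\pm n$ over the closed surface of genus $n$. If the value $c$ of $c_1(\s)$ on the zero section satisfies $|c|\le n-4$, then $(N,\s)$ is extremal.
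\end{prop}

\begin{proof}
The manifold $N$ is obtained from $B^4$ by attaching a handle of genus $n$ along the unknot. To reach $tb=\pm n+1$ we stabilize $B_n$ exactly $2n-2\mp n$ times. This number is at least $|c|$ and has the parity of $c$, so we can arrange $rot=c$. Since $H^2(N)=\Z$, the resulting Stein structure induces $\s$.

Write $\s=\s_{k_0}$ and $w=w_{k_0}$, so that $\delta(N,\s)=w+n$. The homology of $\widehat B_{k_0}$ has top degree $w+n$, where it has dimension one. We may take $C=0$ in~\eqref{eq:bound}.

If the Euler number is $-n$, the numbers $w_k$ that occur are $-(c+2jn)^2/4n$ plus a constant, for $j\in\Z$. As $|c|<n$, they have a strict maximum at $k_0$. So the homology of every other $\widehat B_k$ lies below degree $w+n$, and every $\widehat A_k$ lies in degrees at most $w+1<w+n$.

If the Euler number is $n$, then $k_0=(c+n)/2$ lies between $2$ and $n-2$. So $v$ is a quasi-isomorphism for $k\ge k_0+n$, and $h$ is one for $k\le k_0-2n$. The mapping cone therefore truncates to
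$$\widehat A_{k_0-n}\oplus\widehat A_{k_0}\to\widehat B_{k_0}.$$
By~\eqref{eq:bound}, the two terms on the left lie in degrees at most $w+1+(n-k_0)$ and $w+1+k_0$. Both numbers are less than $w+n$.
\end{proof}

\subsection{The pieces that carry torsion}
The last family of extremal pairs is needed only when $H_1(X)$ has torsion. For $d\ge2$, let the circle act on $S^1\times S^2$ by rotating the first factor $d$ times and the second factor once. Let $T_d$ be a regular orbit. It meets each sphere $\{pt\}\times S^2$ in $d$ points, all of the same sign. Its exterior $M$ is Seifert fibered over the disk, with two exceptional fibers of order $d$, and $H^2(M)=\Z/d$. The fiber slope on $\partial M$ is a framing of $T_d$, and filling along it gives $L(d,1)\#L(d,-1)$.

\begin{prop}\label{prop:torsion}
Fix $d\ge 2$ and a framing of $T_d$. Let $Q$ be obtained from $S^1\times B^3$ by attaching a handle of genus $g$ along $T_d$. If $g$ is large, then $(Q,\s)$ is extremal for every $\s$.
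\end{prop}

\begin{proof}
We have $H_1(Q)=\Z/d\oplus\Z^{2g}$ and $H_2(Q)=0$, and $H^2(Q)=\Z/d$ is generated by the dual of the cocore. Hence $Q$ has $d$ Spin$^c$ structures, all torsion, and $\delta(Q,\s)=g$. For large $g$, reaching the given framing takes at least $d$ stabilizations of $T_d\#B_g$. Switching the sign of one of them changes $rot$ by two, and so changes the Spin$^c$ structure by a generator of $H^2(Q)$. Thus every $\s$ is induced by a Stein structure.

It remains to compute $\HFa(\partial Q,\s)$, which we do in three steps. The bordered invariants of manifolds such as $M$ were studied in~\cite{bgw,hw}. We need only one summand, which we derive directly. Let $\t_0$ be the restriction to $M$ of the torsion Spin$^c$ structure on $S^1\times S^2$, and let $\mu$ be the meridian of $T_d$.

\textsc{Step 1}: The group $\HFK(S^1\times S^2,T_d)$ vanishes in the Spin$^c$ structures that restrict to $\t_0$.

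Identify the Spin$^c$ structures on $S^1\times S^2$ with $\Z$, so that $0$ is the torsion one. Those that restrict to $\t_0$ are the multiples of $d$. Let $J\subset\Z$ be the support of $\HFK$, taken with respect to one of the two basepoints. The Spin$^c$ structures given by the two basepoints differ by the dual of $[T_d]$. So, for a suitable orientation, conjugation shows that $J$ is invariant under $j\mapsto d-j$.

The group $\HFK$ is the sutured Floer homology of $M$ with two sutures of slope $\mu$. For an irreducible sutured manifold with torus boundary, the width of the support of sutured Floer homology in the direction of a class is the sutured Thurston norm of that class~\cite[\S7]{fjr}. The punctured sphere $(\{pt\}\times S^2)\cap M$ misses the sutures and has Euler characteristic $2-d$. So any two elements of $J$ differ by at most $d-2$. Comparing $j$ with $d-j$ gives $J\subset\{1,\dots,d-1\}$.

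\textsc{Step 2}: The sum of $\dim\HFa(\partial Q,\t)$ over all $\t$ with $\t|M=\t_0$ is at most $4^gd$.

Parametrize $\partial M$ by $\mu$ and the fiber slope. Let $D$ be a reduced model of the type $D$ module $\CFD(M,\t_0)$ of~\cite{lot}. The two idempotent summands of $D$ are the $\t_0$-parts of the knot Floer homologies of the cores of the two corresponding fillings~\cite[\S2]{hl}. By Step 1, one of them vanishes, so $D$ is supported in a single idempotent $\iota$. The only basis element of the torus algebra from $\iota$ to itself, other than $\iota$, is a chord $\rho$ of length two. Hence $\delta^1=\rho\otimes\psi$ for a linear map $\psi:D\to D$. The solid torus with meridian $\mu$ has a module of the same form, in the same idempotent, with one generator and $\psi=1$.

We have $\partial Q=M\cup E$, where $E=\Sigma_g\times S^1$ and the $S^1$ factor is glued to $\mu$. Take a bounded model of $\CFA(E)$, and define operators
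$$\partial_k=m_{k+1}(\,\cdot\,,\rho,\dots,\rho)\quad\text{on }\CFA(E)\cdot\iota.$$
Gluing the solid torus to $E$ gives $\#^{2g}S^1\times S^2$, with core $B_g$. By the pairing theorem for knots~\cite[Ch.~11]{lot}, $\sum_k\partial_k$ is the differential of the filtered complex of $B_g$. Here $\partial_k$ shifts the Alexander grading by $k$, and the homology of $\partial_0$ is $\HFK(B_g)$.

Gluing $M$ to $E$ instead, the pairing theorem~\cite[Thm.~1.3]{lot} shows that the sum we want is the dimension of the homology of
$$\Big(\CFA(E)\cdot\iota\otimes D,\ \sum_k\partial_k\otimes\psi^k\Big).$$
Filtering by the Alexander grading, we see that this dimension is at most $4^g\dim D$. The argument applies to every genus and every framing. When $g=0$ it gives an equality, since $\HFK(B_0)$ lies in one Alexander grading. So take $g=0$ and the fiber framing. The L-space $L(d,1)\#L(d,-1)$ has $d$ Spin$^c$ structures that restrict to $\t_0$, and therefore $\dim D=d$.

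\textsc{Step 3}: We find enough classes to attain this bound.

Work in $\HF^-$ over $\F$, and put $e=F_{Q,\s}(1)$. Let $\Lambda$ be the exterior algebra over $\F$ on $H_1(\partial Q)/\Tors=\Z^{2g}$, and let $\nu$ be its top class. Extend $\s$ over the double of $Q$. The double has $b_1=2g$ and $b_2=0$. Since $H^1(Q)\to H^1(\partial Q)$ is onto, a Spin$^c$ structure on it is determined by its restrictions to the two halves.

Surgery on a basis of circles for $H_1/\Tors$ turns the double into a rational homology sphere, on which $\s$ determines a unique Spin$^c$ structure. A rational homology sphere induces an isomorphism of degree zero on $\HF^\infty(S^3)$~\cite[proof of Thm.~9.6]{osabs}, and hence the identity on $\HF^-(S^3)$. By Lemma~\ref{lem:circle} and (F2), the second half of the double sends $\nu e$ to $1$. So $\nu e$ is not divisible by $U$.

Every nonzero element of $\Lambda$ divides $\nu$. Hence $\lambda\mapsto\lambda e$ embeds $\Lambda$ in $\HF^-/U\HF^-\subset\HFa(\partial Q,\s)$. The $d$ Spin$^c$ structures on $Q$ all restrict to $\t_0$ on $M$. They remain distinct on $\partial Q$, because $H^2(Q,\partial Q)=0$. By Step 2, each of the $d$ embeddings is onto. So the top degree of $\HFa(\partial Q,\s)$ is that of $e$, and there it has dimension one.
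\end{proof}

\section{The decomposition of a closed 4-manifold}\label{sec:dec}

In this section we place the pieces of \S\ref{sec:top} inside a closed manifold. Each time we blow up, we extend $\s$ as in (F4).

\begin{prop}\label{prop:dec}
Let $X$ and $\s$ be as in Theorem~\ref{thm:main}. After blowing up $X$, there are a splitting $X=V\cup_ZR$ along a connected 3-manifold and a submanifold $P\subset V$ such that:
\begin{enumerate}[(a)]
\item $(P,\s)$ and $(R,\s)$ are extremal, and both have $b^+>0$;
\item $V$ is obtained from $P$ by attaching 2-handles along null-homologous knots in $\partial P$, with all framings and linking numbers zero;
\item $H_2(Z)\to H_2(X)$ is zero, and $H_1(P)\to H_1(X)$ is onto.
\end{enumerate}
\end{prop}

\begin{proof}
Blow up until the intersection form is odd, $b_2$ is even and $b^-\ge b^+$. An odd indefinite unimodular form is diagonalizable. So $H_2(X)/\Tors$ has an orthogonal basis $u_1,v_1,\dots,u_q,v_q$ with $v_i^2=-1$ and $u_i^2=\epsilon_i=\pm1$, where $\epsilon_1=\epsilon_2=1$. The proof has five steps.

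\textsc{Step 1}: We embed two disjoint sets of pieces that carry the torsion of $H_1(X)$.

Write $\Tors H_1(X)=\bigoplus_j\Z/d_j$, with $d_j\ge 2$. Represent a generator of the $j$-th summand by each of two circles $x_j$ and $x_j'$, all these circles being disjoint. Let $X^\circ$ be the complement of their tubular neighborhoods. Since $H_1(X^\circ)=H_1(X)$, the image of
$$\partial:H_2(X^\circ,\partial X^\circ)\to H_1(\partial X^\circ)$$
is free, with basis the classes $d_jx_j$ and $x_j-x_j'$. Choose relative cycles $S_j$ and $C_j$, where $\partial S_j$ is the knot $T_{d_j}$ on the boundary component around $x_j$, and $\partial C_j$ consists of push-offs of $x_j$ and $-x_j'$.

By duality, the coordinates of $\partial$ in this basis are given by intersection with closed classes $\tau_j,\eta_j\in H_2(X^\circ)$. Thus $\tau_j\cdot S_j=\eta_j\cdot C_j=1$, all other products of these classes with the $S_k$ and $C_k$ vanish, and they are orthogonal to every closed class. In particular they are torsion in $H_2(X)$.

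Lift $u_i$ and $v_i$ to $H_2(X^\circ)$. By adding multiples of the $\tau_j$ and $\eta_j$, we make the lifts orthogonal to all $S_j$ and $C_j$. Next, for each $j<k$, we add multiples of $\tau_k$ and $\eta_k$ to $S_j$ and $C_j$, so that both become orthogonal to $S_k$ and $C_k$. The cycle $S_j-d_jC_j$ has boundary homologous to $d_jx_j'$. Adding a chain in the two boundary components around $x_j$ and $x_j'$, we obtain a cycle $S_j'$ whose boundary is the knot $T_{d_j}$ around $x_j'$. Adding a multiple of $\tau_j$ to it, we arrange that $S_j\cdot S_j'=0$.

Now any two different cycles among the $u_i,v_i,S_j,S_j'$ have intersection number zero. Represent them by connected embedded surfaces with the stated boundaries. Two intersection points of opposite sign can be removed by tubing one surface along an arc in the other, so we may take the surfaces to be disjoint. Let $Q_j$ be the union of neighborhoods of $x_j$ and $S_j$, and define $Q_j'$ in the same way. Adding trivial handles to a surface raises its genus without changing the framing of its boundary. So by Proposition~\ref{prop:torsion} we may assume that all $Q_j$ and $Q_j'$ are extremal.

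\textsc{Step 2}: We embed disk bundles that carry $H_2(X;\Q)$.

For a large integer $a$, put
$$\sigma_i=au_i+v_i,\qquad\sigma_i'=u_i+\epsilon_iav_i,\qquad n_i=|\epsilon_ia^2-1|.$$
These two classes are primitive and orthogonal, and each has square $\pm n_i$. To represent $\sigma_i$, take $a$ push-offs of the surface $u_i$ that meet pairwise in one point, resolve the intersections, and tube the result to a push-off of $v_i$. Represent $\sigma_i'$ similarly. The two surfaces meet in $2a$ points, which we remove by adding $a$ tubes. Each surface then has genus $a^2/2+O(a)$, while $n_i=a^2\pm1$ and the values of $c_1(\s)$ on them are $O(a)$.

So for large $a$ we can add trivial handles until both surfaces have genus $n_i$, and their neighborhoods are extremal by Proposition~\ref{prop:bundle}. The construction takes place near $u_i$, $v_i$ and arcs between them, so all the pieces are disjoint. Finally we exchange the names of $\sigma_1$ and $\sigma_1'$.

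Let $P_1$ be the boundary connected sum, along arcs in $X$, of the $Q_j$ and the neighborhoods of the $\sigma_i$. Define $P_2$ in the same way from the $Q_j'$ and the $\sigma_i'$. Then $P_1$ and $P_2$ are disjoint and extremal. Both have $b^+>0$, since $\sigma_2$ and $\sigma_1'$ have positive square. The maps $\Tors H_1(P_1)\to\Tors H_1(X)$ and $\Tors H_1(P_2)\to\Tors H_1(X)$ are isomorphisms. The lattices $H_2(P_1)$ and $H_2(P_2)$ are nondegenerate, and each is the orthogonal complement of the other in $H_2(X)/\Tors$.

\textsc{Step 3}: Let $W$ be the closure of $X\setminus(P_1\cup P_2)$. We show that $\Tors H_1(\partial P_1)\to\Tors H_1(W)$ is an isomorphism.

Consider the restriction $H^2(X)\to H^2(P_2)$. By universal coefficients it is an isomorphism on torsion subgroups. Modulo torsion it is onto, because $H_2(P_2)$ is a primitive sublattice, and its kernel is spanned by the duals of the $\sigma_i$. These duals restrict to zero on $P_2$. So the restriction is onto, and its kernel is the image of $H_2(P_1)$. It follows that
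$$\operatorname{coker}\big(H^2(X)\to H^2(P_1)\oplus H^2(P_2)\big)\cong H^2(P_1)/H_2(P_1).$$
Call this finite group $\Gamma$. By duality, the homology sequences of the pairs $(P_1,\partial P_1)$ and $(X,W)$ become
$$0\to\Gamma\to H_1(\partial P_1)\to H_1(P_1)\to0,$$
$$0\to\Gamma\to H_1(W)\to H_1(X)\to0,$$
and the inclusion of pairs maps the first to the second by the identity on $\Gamma$. As $\Gamma$ is finite, both sequences stay exact on passing to torsion subgroups. The claim follows from the five lemma.

\textsc{Step 4}: We get rid of the homologically essential 2-handles.

Build $W$ from $\partial P_1$ with handles of index $1$, $2$ and $3$. Let $P$ be the union of $P_1$ with the 1-handles, which is extremal. Put $Y=\partial P$ and let $W'$ be the rest of $W$. Let $L\subset H_1(Y)$ be the subgroup generated by the attaching circles of the 2-handles, so that $H_1(W)=H_1(W')=H_1(Y)/L$. By Step 3, $L$ maps isomorphically onto a direct summand of $H_1(Y)/\Tors$. After handle slides, we may assume that the attaching circles $K_1,\dots,K_p$ form a basis of $L$ and that all the others are null-homologous.

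For each $k\le p$, choose a closed surface $G_k\subset Y$ that has intersection number one with $K_k$ and zero with every other attaching circle. Tube it along arcs of the attaching link until it meets the link in a single point, and keep only the component through that point. Then add trivial handles until $G_k\times D^2$ is extremal. Since $H_2(P)$ is free and nondegenerate, $G_k$ is null-homologous in $P$, and hence in $X$.

Attach the handles along $K_1,\dots,K_p$ one at a time, following each by a collar. In the level just above the $k$-th handle, $G_k$ minus a disk is a Seifert surface for the belt circle. Push its interior into the next collar, so that the height function on it has one maximum and otherwise only saddles. Let $\widehat G_k$ be its union with the cocore of the handle. The closed surfaces $\widehat G_k$ are disjoint, and $\widehat G_k$ is homologous to $G_k$ in $W'$. So it has a neighborhood $\widehat G_k\times D^2$ on which $c_1(\s)=0$.

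Let $W''$ be the complement of these neighborhoods in $W'$. Removing a neighborhood of a cocore deletes that 2-handle. Each saddle of $\widehat G_k$ then contributes a 2-handle to the complement, and the maximum contributes a 3-handle~\cite[\S6.2]{gs}. Thus $W''$ is built from $Y$ with 2-handles and 3-handles only. Reorder them so that the 2-handles come first. Let $V$ be the union of $P$ with these 2-handles, let $Z=\partial V$, and let $R$ be the closure of $X\setminus V$.

\textsc{Step 5}: We check the three properties.

The manifold $Z$ is obtained by surgery on a link in $Y$, so it is connected. Turning the 3-handles over, we see that $R$ is obtained from the disjoint union of $P_2$ and the $\widehat G_k\times D^2$ by attaching 1-handles. So $R$ is a boundary connected sum of these pieces and copies of $S^1\times B^3$. This proves (a).

Let $\kappa\in H_1(Y)$ be the class of an attaching circle of $V$. It vanishes in $W'$, so $\kappa\in L$. It also bounds in the complement of $\widehat G_k$, which is homologous to $G_k\subset Y$. Hence $\kappa\cdot G_k=0$ for every $k$, and so $\kappa=0$. The capped Seifert surfaces of the attaching circles lie in $W$. They are therefore orthogonal to all the $\sigma_i$ and $\sigma_i'$, and so they are torsion in $H_2(X)$. Thus all framings and linking numbers vanish, which proves (b).

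The image of $H_2(Z)$ in $H_2(R)$ lies in the radical of the intersection form of $R$. This radical is spanned by the $\widehat G_k$, which are null-homologous in $X$. Finally, $R$ has only handles of index at most two, so $X$ is obtained from $P$ by attaching handles of index at least two. This proves (c).
\end{proof}

\section{The comparison theorems}\label{sec:comp}

By (F4), blowing up changes neither invariant, except possibly for the sign. So we may assume that $X=V\cup_ZR$ and $P$ are as in Proposition~\ref{prop:dec}.

Consider a manifold $N$ obtained from $P$ by attaching 1-handles, and then 2-handles along null-homologous knots with all framings and linking numbers zero. We call such a manifold a \emph{null extension} of $P$. An extension of $\s|P$ to $N$ is determined by the values of $c_1$ on the capped Seifert surfaces, and these can be any even numbers. The capped surfaces span the radical of the intersection form of $N$, which is rationally the image of $H_2(\partial N)$. So exactly one extension is torsion on $\partial N$, namely the one for which all the values are zero. We always use this extension. On $V$ it is $\s|V$.

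Replace the 2-handles of $V$, one after another, by handles of higher genus along the same framed knots. Since the linking numbers vanish, each knot is still null-homologous and zero-framed when its turn comes. By Proposition~\ref{prop:null} we can choose the genera in succession so that the result $\tV$ is extremal. It is a null extension of $P$. Put $\tZ=\partial\tV$. Let $a_1,b_1,\dots,a_r,b_r$ be the circles running over the new pairs of 1-handles, and put
$$\omega=a_1\wedge\dots\wedge a_r\in\A(\tV).$$

\begin{prop}\label{prop:div}
In both theories, $\dv F_V(z)=\dv F_{\tV}(z\omega)$ for every homogeneous $z\in\A(P)$.
\end{prop}

\begin{proof}
It suffices to find homomorphisms between $H^-(Z)$ and $H^-(\tZ)$, one in each direction, that carry each of the two elements to the other up to sign.

Attaching a 2-handle along a zero-framed meridian of a dotted circle erases that circle from a Kirby diagram. Erasing one component of the Borromean rings unlinks the other two. So if we attach such 2-handles to $\tV$ along all the $a_l$, we obtain
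$$V_a\cong V\,\natural\, r(S^1\times B^3),$$
where the remaining new 1-handles are those of the $b_l$. Define $V_b$ in the same way with the roles exchanged. These identifications are the identity on $P$.

Attach 3-handles to $V_b$ along the belt spheres of the 1-handles of the $a_l$. This gives a cobordism from $\tZ$ to $Z$ whose union with $\tV$ is $V\#r(S^1\times S^3)$. Surgery on the circles $a_l$ turns this union into $V$. By (F2) and Lemma~\ref{lem:circle}, the cobordism sends $F_{\tV}(z\omega)$ to $\pm F_V(z)$. Each sum over Spin$^c$ structures here has one term, since $V$ and $V\#r(S^1\times S^3)$ have only one Spin$^c$ structure that extends $\s|P$ and is torsion on $Z$.

For the other direction, let $V'$ be the result of surgery on the circles $a_l$ in the interior of $\tV$. Its diagram is obtained by changing the corresponding dots to zeros, so $V'$ is a null extension of $P$ with boundary $\tZ$. Lemma~\ref{lem:circle} gives $F_{V'}(z)=\pm F_{\tV}(z\omega)$. Now $V'$ is also obtained from $V_a$ by attaching a zero-framed 2-handle along a meridian of each of the $r$ added attaching circles. To see this, cancel the added handles against the dotted circles: the meridians then take the place of the dotted circles. Hence $V'$ is the union of $V$ with a cobordism from $Z$ to $\tZ$. By (F2), this cobordism sends $F_V(z)$ to $\pm F_{V'}(z)$. Again each sum has one term, by the uniqueness of the Spin$^c$ structure on a null extension.
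\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:module}]
Let $\t$ be the restriction to $\tZ$ of the Spin$^c$ structure of $\tV$. Part (a) is Proposition~\ref{prop:top}, which also shows that $e=\pm F_{\tV}(1)$ modulo torsion.

The maps $H_1(P)\to H_1(X)$ and $H_1(\tZ)\to H_1(\tV)$ are onto. Choose splittings of both modulo torsion. The first lets us regard $z\in\A(X)$ as an element of $\A(P)$. The second lifts $z\omega\in\A(\tV)$ to an element $\theta(z)\in\A(\tZ)$. By (F2) and Proposition~\ref{prop:div},
$$\dv(\theta(z)\cdot e)=\dv F_{\tV}(z\omega)=\dv F_V(z).$$

We now compute the right-hand side. Apply Proposition~\ref{prop:top} to $R$, whose boundary is $-Z$, and then use (F3). The lowest nonzero graded piece of $H^+(Z,\s)/\Tors$ lies in degree $-\delta(R,\s)$. It is infinite cyclic, and is generated by a class $y$ with $\langle y,F_R(1)\rangle=1$. Put $m=\dv(\partial y)$.

Since $b^+(R)>0$, the element $F_R(1)$ pairs trivially with the kernel of $\partial$. So no nonzero multiple of $y$ lies in this kernel, and $m\ge1$. The isomorphism of Theorem~\ref{thm:klt} preserves relative degrees, so it matches the classes $y$ of the two theories up to sign and torsion. It also commutes with $\partial$. Hence $m$ is the same in both theories.

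Let $z$ have degree $d(\s)$. By~\eqref{eq:delta}, $\delta(V,\s)+\delta(R,\s)=d(\s)+1$, so $F_V(z)$ has degree $1-\delta(R,\s)$. Since $b^+(V)>0$, we can write $F_V(z)=\partial y'$, where $y'$ has the degree of $y$. Modulo torsion $y'=ky$ for an integer $k$, and $k=\pm I_{X,\s}(z)$ by (F4). Therefore $\dv F_V(z)=m\,|I_{X,\s}(z)|$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:klt} to $(\tZ,\t)$. The isomorphism preserves relative degrees, so by Theorem~\ref{thm:module}(a) it matches the two classes $e$ up to sign and torsion. It is $\A(\tZ)$-linear, so $\theta(z)\cdot e$ has the same divisibility in both theories. By Theorem~\ref{thm:module}(b),
$$|\Phi_{X,\s}(z)|=|\SW_{X,\s}(z)|$$
for every $z$ of degree $d(\s)$. The group of all such $z$ is thus the union of the kernels of $\Phi_{X,\s}-\SW_{X,\s}$ and $\Phi_{X,\s}+\SW_{X,\s}$. A group is never the union of two proper subgroups, so one of these two maps is zero on it. In all other degrees both invariants vanish.
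\end{proof}

\end{document}
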